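\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{algo}{Algorithm}

\title{\bf Exact matrix completion without incoherence\\ via predictive assignment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A matrix of low rank is often determined by a small random set of its entries. Known polynomial-time guarantees for recovering it have two limitations. They require the singular vectors to be spread out, and they ask for more entries than are needed to determine the matrix. We remove both limitations for matrices of small rank by adapting \emph{predictive assignment}, the community detection strategy of Bhadra, Pensky and Sengupta. A submatrix is completed up to a small fraction of errors, and every remaining row and column is then fitted separately. For every $n\times n$ rational matrix whose rank is at most a small power of $\ln n$, and every sampling rate $p\le 1/2$, the probability that the matrix is identifiable but the algorithm fails tends to zero. The threshold is $p=1-n^{-1/g}$, where $g$ is the size of the smallest support in the row or column space. For arbitrary rank $r$, the algorithm succeeds within a factor $\mathrm{poly}(r)$ of this threshold. The main ingredient is a polynomial-time method that recovers $99\%$ of the entries of any rank-$r$ matrix exactly from $n\,\mathrm{poly}(r)$ random entries.
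\end{abstract}

\noindent{\it Keywords:} Matrix Completion, Identifiability, Incoherence, Sharp Threshold, Iterative Reweighting, Computational Efficiency

\section{Introduction}

Low rank is a standard model for partially observed tables, such as ratings and pairwise measurements. In the basic completion problem, each entry of an $n\times n$ matrix $M$ of rank $\rho$ is revealed independently with probability $p$, and the task is to compute the others. The matrix is \emph{identifiable} if no other real matrix of rank at most $\rho$ has the same revealed entries.

Efficient methods are known when $M$ is \emph{incoherent} \cite{CR,CT,KMO}. The coherence $\mu$ is the least number such that every unit vector $f$ in the row or column space has $\max_i f_i^2\le\mu\rho/n$. The standard guarantees require $p$ to exceed a large multiple of $\mu\rho\ln n/n$.

How much does this requirement lose? Consider the rank-two matrix
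\begin{equation}\label{eq:example}
M_{i,j}=2^{i+j}+3^{i+j}.
\end{equation}
Its coherence is at least $4n/9$, so these guarantees say nothing about it. Yet any two of its rows are independent, as are any two columns, and we shall see that about $n\ln n$ random entries suffice to recover it. The underlying mismatch is that rescaling rows and columns changes the coherence but has no effect on identifiability. This leaves a basic question open: \emph{can a randomly sampled low-rank matrix be completed in polynomial time as soon as it is identifiable?}

In this paper we answer the question affirmatively for every rank up to a small power of $\ln n$, and up to a factor polynomial in the rank in general. The approach comes from Bhadra, Pensky and Sengupta \cite{BPS}. They cluster a small subgraph, estimate a parameter that links it to the rest of the network, and assign each remaining node by a vector computation. Their central observation is that the assignment can be free of errors even when the subgraph solution is not.

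Our method has the same three steps. Step 1 selects a submatrix in which every direction of $M$ is well represented. Step 2 completes most of this submatrix and estimates the factors of $M$ there. Step 3 assigns a factor vector to each remaining row and column. The idea is used a second time inside Step 2. There an estimate is refined over many rounds on a single sample, each round spoils a few rows and columns, and predictive assignment restores them.

Section \ref{sec:prior} reviews earlier work. Section \ref{sec:method} describes the method and Section \ref{sec:theory} states its guarantees. Section \ref{sec:examples} gives examples, and Section \ref{sec:discussion} discusses limitations. The proofs are in the supplementary material.

\subsection{Prior methodologies}\label{sec:prior}

Cand\`es and Recht \cite{CR} showed that nuclear norm minimization completes incoherent matrices. After improvements in \cite{CT,Gross,Recht,Chen}, Ding and Chen \cite{DC} obtained the condition $p\ge C\mu\rho\ln(2\mu\rho)\ln n/n$. Cand\`es and Tao \cite{CT} showed that some matrices of coherence $\mu$ need $p$ of about $\mu\rho\ln n/n$. Guarantees for nonconvex methods, such as that of \cite{KMO}, typically involve the condition number as well. No improvement of the logarithms or constants in such bounds would cover \eqref{eq:example}. Coherent matrices can be handled if the sampling is tailored to the matrix or is adaptive \cite{CBSW,KS}, but that changes the model.

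The algebraic approach \cite{KTT,PBN} studies when a \emph{generic} matrix is identifiable. It does not provide a polynomial-time algorithm near the threshold. Sharp uniqueness thresholds are also known for related distance problems, for generic points \cite{LNPR} and for arbitrary points on a line \cite{Zakharov}. For worst-case observation patterns, completion is NP-hard even at constant rank \cite{Peeters}; see \cite{HMRW} for related hardness results.

The closest work known to us is that of Kelner, Li, Liu, Sidford and Tian \cite{KLLST}. They complete $99\%$ of the rows and columns of an arbitrary matrix to a prescribed accuracy, and they repair the rest by regression. This two-stage plan for matrix completion is theirs. Their sample size is nearly linear in the rank, which is much better than ours. However, it carries logarithmic factors in the dimension and the accuracy, and their repair stage needs a quantitative regularity condition on the singular spaces. Our first stage is exact and has no logarithmic factors, and our second stage needs only identifiability.

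We use several established tools. Sign-pattern counts were applied to completion in \cite{SAJ}, and the factorization norm with Grothendieck's inequality in \cite{SS,HSS}. Bases of maximal volume are classical \cite{GT}. Our reweighting is related to Forster's transform \cite{Forster}, to Clarkson's algorithms \cite{Clarkson}, and to the leverage reweighting of \cite{CLMMPS}. The last two are also the source of our leave-one-out estimates.

\section{Predictive assignment}\label{sec:method}

We first fix notation. Let $\Omega$ be the set of observed positions and put $\Omega_i=\{j:(i,j)\in\Omega\}$. We write $M_{i,.}$, $M_{.,j}$ and $M_{(I,J)}$ for a row, a column and a submatrix.

A set of columns \emph{spans} if it spans the column space of $M$. Equivalently, no nonzero vector of the row space vanishes on it. A \emph{basis} is a spanning set of size $\rho$. The same terms apply to rows. A \emph{list} is a sequence in which repetition is allowed.

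The norm $\gamma_2(W)$ is the least value of $\max_i\|w_i\|_2\,\max_j\|w'_j\|_2$ over all factorizations $W_{i,j}=\langle w_i,w'_j\rangle$. The algorithm knows $p$, a bound $r\ge1$ on the rank, and a bound $L$ on the bit length of the entries. The symbols $C_0,C_1,C_2,C$ denote sufficiently large absolute constants.

\begin{algo}[Completion via predictive assignment]\label{alg:main}
The input is the observed entries, the numbers $p,r,L$, and an integer $s\ge100r^2$.
\begin{enumerate}
\item Select a set $I^*$ of rows and a set $J^*$ of columns (Section \ref{sec:step1}).
\item Run Algorithm \ref{alg:partial} on $M_{(I^*,J^*)}$ and estimate the factors (Section \ref{sec:step23}).
\item Assign a factor vector to every row and column (Section \ref{sec:step23}).
\end{enumerate}
\end{algo}

\subsection{The basic solver: completing most entries}

Let $A$ be an $N\times N$ matrix of rank at most $r$, and let $\eta\in(0,1)$ be the fraction of errors that we allow. In this subsection $\Omega$ denotes the observed positions of $A$. Put
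\[
m=\lceil C_1r^2/\eta\rceil,\qquad \eps=m^{-16},\qquad \Lambda=6L+N+3,\qquad \delta=2^{L-\Lambda}.
\]
The solver keeps an estimate $X$, a precision $\lambda$, and weights $a_i,b_j\ge1$. It works with the scaled matrices
\[
B_{i,j}=\frac{A_{i,j}}{\lambda a_ib_j},\qquad Y_{i,j}=\frac{X_{i,j}}{\lambda a_ib_j}.
\]

A \emph{row assignment} from an estimate $Y$, with parameters $(k,\kappa)$, proceeds as follows. Draw a list $I$ of $k$ independent uniform rows, called the seeds. For each row $i$ separately, consider the constraints
\begin{equation}\label{eq:lp}
\Big|B_{i,j}-\sum_{l\in I}c_lY_{l,j}\Big|\le4r\kappa,\qquad j\in\Omega_i,
\end{equation}
on a vector $c\in\mathbb R^k$ with $\|c\|_1\le2r$. While the constraints are infeasible, discard a minimal infeasible subset of them. Then take a feasible $c$ and output the row $\sum_lc_lY_{l,.}$. The output matrix has rank at most $k$. A \emph{column assignment} is the transposed operation.

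\begin{algo}[Partial completion]\label{alg:partial}
Start with $X=0$, $\lambda=2^L$ and all weights equal to $1$. Repeat the following round until $\lambda=\delta$, for at most $T=200r^2m^{15}\Lambda$ rounds.
\begin{enumerate}
\item[(a)] \emph{Assign.} Obtain $Y'$ from $Y$ by a row assignment with parameters $(m^5,1)$. Obtain $Y''$ from $Y'$ by a column assignment with parameters $(m^2,26r^2)$.
\item[(b)] \emph{Reweight.} Among the observed positions with $|B_{i,j}-Y''_{i,j}|>m^2$, find a maximal set with no two in the same row or column. If it has at least $\lfloor\eps N/4\rfloor$ positions, take exactly that many, double the weights of their rows and columns, and end the round.
\item[(c)] \emph{Refine.} Otherwise let $Z$ be $B-Y''$ with the rows and columns of that set replaced by zeros. Find $W$ with $\gamma_2(W)\le2m^9$ for which $\sum_\Omega(Z_{i,j}-W_{i,j})^2$ exceeds its minimum over $\{\gamma_2\le m^9\}$ by at most $1$. Round $Y''+W$ to the nearest multiples of $1/2$, undo the scaling, and truncate to $[-2^L,2^L]$. This is the new $X$. Halve $\lambda$.
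\end{enumerate}
Finally, round each entry of $X$ to the nearest fraction with denominator at most $2^L$.
\end{algo}

\subsection{Step 1: submatrix selection}\label{sec:step1}

A uniformly chosen submatrix can miss a direction that lives on few rows or columns, so Step 1 searches for such directions.

We first extract from $\Omega$ a collection of $16r^2$ independent \emph{batches}, each a Bernoulli sample of rate $q=p/(16r^2)$. Their union has rate at most $p$, so this can be done by thinning $\Omega$ and labelling the surviving positions at random. Every test, fit and partial completion below uses a new batch.

Suppose that a batch reveals at least $k$ entries of a row within a set $J$ of columns. Then the row can \emph{draw} $k$ independent uniform columns of $J$ and see its entries there. To do so, order the revealed entries at random. When $u$ distinct columns have been used, repeat a uniform one of them with probability $u/|J|$, and otherwise take the next revealed entry. Columns draw rows in the same way. A row or column with too few revealed entries is skipped.

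Put $\eta=s^{-20}$, $h=\lceil40\ln n\rceil$ and $N_0=\lceil(2r/\eta)^{C_0}/q\rceil$. Let $G$ be the least multiple of $N_0$ with $qG\ge2hs^2$. The \emph{column search} starts with the subspace $\UU=\{0\}$ and repeats the following operations.

\begin{enumerate}
\item[(i)] Flag each column whose entries in a new batch agree with no vector of $\UU$. If fewer than $G$ columns are flagged, stop. Otherwise let $J$ consist of $G$ flagged columns.

\item[(ii)] Build vectors $y_1,y_2,\ldots\in\mathbb Q^J$, starting with none. Each row draws $h$ lists of $s^2$ columns of $J$. The row is flagged if, on more than half of these lists, no linear combination of the current $y_l$ matches its entries. If fewer than $N_0$ rows are flagged, go to (iii). Otherwise take $N_0$ flagged rows, cut the resulting $N_0\times G$ submatrix into squares, and run Algorithm \ref{alg:partial} on each square. Append a uniformly chosen row of the result to the $y_l$, and repeat the test.

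\item[(iii)] Choose $j_0\in J$ uniformly. Each row draws $h$ lists of $s$ columns of $J$. On each list it finds a combination of the $y_l$ that matches its entries, if one exists, and evaluates it at $j_0$. The most frequent value is its prediction. Enlarge $\UU$ by the vector of predictions, which estimates $M_{.,j_0}$.
\end{enumerate}

The algorithm reports failure if either loop would add an $(r+1)$th vector. The search therefore uses at most $(r+1)+r(2r+2)\le6r^2$ batches.

If the entries of every column on $\Omega$ now agree with exactly one vector of $\UU$, output these vectors and stop. Otherwise let $J^*$ be the union of all the sets $J$ and the last set of flagged columns, padded arbitrarily to size
\[
N=\min\{n,(r+1)G\}.
\]
Obtain $I^*$ in the same way from the transposed search.

\subsection{Steps 2 and 3: estimation and assignment}\label{sec:step23}

In Step 2, let $X$ be the output of Algorithm \ref{alg:partial} on $M_{(I^*,J^*)}$; report failure if $N<N_0$. Choose $s^4$ rows of $I^*$ and $s^4$ columns of $J^*$ independently and uniformly. Let $X_{(I_0,J_0)}$ be a largest nonsingular submatrix of their intersection. When it is correct and has size $\rho$,
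\begin{equation}\label{eq:link}
M_{i,j}=u_iv_j,\qquad u_i=M_{(i,J_0)}M_{(I_0,J_0)}^{-1},\qquad v_j=M_{(I_0,j)}.
\end{equation}
These factors play the role of the structural link in \cite{BPS}. We estimate $v_j$ by $\widehat v_j=X_{(I_0,j)}$ for $j\in J^*$.

Step 3 has three passes. Put $\tau=\lceil(\ln n)^{2/3}\rceil$.
\begin{enumerate}
\item[(P1)] Each row $i\in I^*$ draws $\tau$ lists of $s^4$ columns of $J^*$ and solves $u\widehat v_j=M_{i,j}$ on each list. Let $\widehat u_i$ be the most frequent solution, or zero if there is none.
\item[(P2)] Each column $j$ of $M$ draws $\tau$ lists of $s^4$ rows of $I^*$ and solves $\widehat u_iv=M_{i,j}$ on each list. If every list has a unique solution and these solutions coincide, assign that solution to $j$.
\item[(P3)] Discard the $\widehat u_i$ and $\widehat v_j$, and use all of $\Omega$. Whenever the observed entries of a row in the assigned columns determine its factor uniquely, assign that factor. Do the same for columns, and repeat until nothing changes.
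\end{enumerate}
If every row and column has been assigned, output the products \eqref{eq:link}.

We add two remarks on the method.

\begin{remark}
\textbf{The role of the weights.}
Exact recovery takes $\Lambda$ refinements, and each may spoil a fixed fraction of the rows. Predictive assignment restores a spoiled row if it is a bounded combination of typical rows. A row that cannot be restored is too large in some direction, and doubling its weight shrinks it. A volume potential limits the total number of doublings, so most entries are eventually known to high precision.
\end{remark}

\begin{remark}
\textbf{Computational complexity.}
A minimal infeasible subset of \eqref{eq:lp} can be found with $|\Omega_i|$ linear programs. Operation (c) is a semidefinite program over a bounded set with nonempty interior, and it is solved only approximately. Algorithm \ref{alg:partial} is called only when $m\le N$. Its estimates are multiples of $\delta$ in $[-2^L,2^L]$, and its weights are at most $2^T$. Everything else is exact linear algebra and continued fractions. The running time is thus polynomial in $n$ and $L$, with an exponent that does not depend on $r$.
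\end{remark}

\section{Theoretical results}\label{sec:theory}

We make two assumptions.

\medskip
\noindent{\bf A1.} Each entry is observed independently with a known probability $p$.

\noindent{\bf A2.} The matrix has rank $\rho\le r$. Its entries are fractions whose numerators and denominators are at most $2^L$ in absolute value.
\medskip

The number $L$ affects only the running time. Nothing is assumed about the singular vectors or the singular values.

For $M\ne0$ and $n\ge2$, let $g$ be the least number of nonzero coordinates of a nonzero vector in the row space or the column space. This number is unchanged by rescaling rows and columns. A unit vector with $g$ nonzero coordinates has a coordinate of square at least $1/g$, so
\begin{equation}\label{eq:gmu}
g\ge n/(\mu\rho).
\end{equation}

Let $\mathcal S$ be the event that the observed columns of every row span and the observed rows of every column span. Suppose that a nonzero vector $f$ of the row space vanishes on $\Omega_i$. Adding $f$ to row $i$ then changes no observation and does not raise the rank. The same holds for columns. Hence identifiability implies $\mathcal S$, and taking $f$ with $g$ nonzero coordinates gives
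\begin{equation}\label{eq:necessary}
\PP(M\text{ is identifiable})\le\PP(\mathcal S)\le\big(1-(1-p)^g\big)^n .
\end{equation}
For $p\le1/2$, a rate of order $\ln n/g$ is therefore necessary.

Our first theorem concerns the basic solver. It is the counterpart of weak consistency in community detection.

\begin{theorem}[Partial completion]\label{th:partial}
Let $A$ be an $N\times N$ matrix satisfying {\bf A1} and {\bf A2}, and let $\eta\in(0,1)$. If $pN\ge(2r/\eta)^{C_0}$, then with probability at least $1-7e^{-N}$ the output of Algorithm \ref{alg:partial} equals $A$ in all but $\eta N^2$ positions.
\end{theorem}

For fixed $r$ and $\eta$, this requires only a bounded number of observations per row on average. The next theorem removes the remaining errors, for matrices of any rank.

\begin{theorem}[Arbitrary rank]\label{th:allranks}
Let $M\ne0$ satisfy {\bf A1} and {\bf A2}, let $\alpha\in(0,1)$, and take $s=\lceil C_2r^2/\alpha\rceil$. If
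\[
p\ge(2r/\alpha)^{C}\,\frac{\ln n}{g},
\]
then Algorithm \ref{alg:main} outputs $M$ with probability at least $1-\alpha$.
\end{theorem}

By \eqref{eq:necessary}, for fixed $\alpha$ this rate is optimal for each individual matrix up to a factor polynomial in $r$. Our main result shows that nothing is lost when the rank is small.

\begin{theorem}[Recovery whenever identifiable]\label{th:main}
There are a constant $c>0$ and a sequence $\zeta_n\to0$ with the following property. Let $M\ne0$ satisfy {\bf A1} and {\bf A2} with $r\le(\ln n)^{c/20}$ and $p\le1/2$, and take $s=\lfloor(\ln n)^c\rfloor$. Then
\[
\PP(\mathcal S\text{ holds and Algorithm \ref{alg:main} does not output }M)\le\zeta_n .
\]
In particular, the probability that $M$ is identifiable but is not recovered is at most $\zeta_n$.
\end{theorem}

Thus the event $\mathcal S$, which every method needs, is also enough for efficient recovery. This locates the threshold for each matrix.

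\begin{corollary}[Sharp threshold]\label{cor:threshold}
Fix $\gamma\in(0,1)$, and assume the conditions of Theorem \ref{th:main}. If $(1-p)^g\le n^{-1-\gamma}$, then Algorithm \ref{alg:main} outputs $M$ with probability tending to one. If $(1-p)^g\ge n^{-1+\gamma}$, then $M$ is identifiable with probability tending to zero.
\end{corollary}

\begin{remark}
Since $1-p\le e^{-p}$, the rate $p=(1+\gamma)\ln n/g$ suffices whenever it is at most $1/2$. By \eqref{eq:gmu}, the same holds for $p=(1+\gamma)\mu\rho\ln n/n$. For the ranks in Theorem \ref{th:main}, this matches the lower bound of \cite{CT}, including its leading constant.
\end{remark}

\section{Examples}\label{sec:examples}

The contribution of this paper is theoretical, and we report no numerical experiments. The following examples illustrate Corollary \ref{cor:threshold} at fixed rank.

\medskip
\noindent\textbf{Factors in general position.} If every $\rho$ rows and every $\rho$ columns are independent, then $g=n-\rho+1$. The threshold is $(1+o(1))\,n\ln n$ observed entries, whatever the rank.

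\medskip
\noindent\textbf{A highly coherent matrix.} The matrix \eqref{eq:example} has $g=n-1$ and $L=O(n)$. It is recovered in polynomial time at the rate $(1+\gamma)\ln n/n$, although its coherence is of order $n$.

\medskip
\noindent\textbf{Small blocks.} Let $M$ consist of $\rho$ diagonal $b\times b$ blocks of ones, with $b/\ln n\to\infty$. Then $g=b=n/(\mu\rho)$, and the threshold is $(1+o(1))\ln n/b$. Here high coherence reflects a real lack of information, and \eqref{eq:gmu} is an equality.

\section{Discussion}\label{sec:discussion}

For randomly sampled matrices of small rank, efficient completion requires no more than identifiability. As in \cite{BPS}, a mostly correct solution on part of the data is enough, because the remaining rows and columns can be fitted one at a time.

The result has clear limits. For ranks above a small power of $\ln n$, we reach the threshold only up to a factor polynomial in the rank. For incoherent matrices of large rank, the bounds in \cite{DC,KLLST} are better than ours. The exponents in our proofs are large, so the algorithm is not practical as it stands. We also assume noiseless observations. A sample size linear in the rank, and a version that is stable under noise, remain open.

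\newpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{A\arabic{section}}
\renewcommand{\theequation}{A\arabic{equation}}
\begin{center}
{\Large\bf Supplementary material: Technical proofs}
\end{center}

Besides standard tail bounds, we use three published results.
\begin{itemize}
\item \emph{Warren's bound} \cite{Warren,Alon}. If $K\ge\ell$, then $K$ real polynomials of degree at most $d$ in $\ell$ variables have at most $(8edK/\ell)^\ell$ sign patterns in $\{-,0,+\}^K$.
\item \emph{Grothendieck's inequality} \cite{Krivine}. For real matrices $D$ and $H$,
\[
\Big|\sum_{i,j}D_{i,j}H_{i,j}\Big|\le2\gamma_2(H)\max_{\sigma_i,\sigma'_j=\pm1}\sum_{i,j}D_{i,j}\sigma_i\sigma'_j .
\]
\item \emph{Helly's theorem.} If finitely many convex sets in $\mathbb R^k$ have empty intersection, then so do some $k+1$ or fewer of them.
\end{itemize}

\section{Proof of Theorem \ref{th:partial}}

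Choose $C_1$ large, so that $m/r^2$ is large, and then $C_0$ so that $pN\ge m^{153}$. Put $\xi=m^{-50}$. We show that Algorithm \ref{alg:partial} maintains the invariant
\begin{equation}\label{eq:inv}
|Y_{i,j}-B_{i,j}|\le1\quad\text{for all but at most }\eps N^2\text{ positions}.
\end{equation}
It holds initially, and doubling weights preserves it.

\medskip
\noindent\textbf{A uniform property of the sample.}
Call $\Omega$ \emph{balanced} if
\begin{equation}\label{eq:bal}
\big|\,|E\cap\Omega|-p|E|\,\big|\le\xi pN^2
\end{equation}
for every set $E=\{(i,j):|Z_{i,j}|>1\}$ defined by a real matrix $Z$ of rank at most $2m^2$. These sets include all rectangles. Because the property is uniform in $Z$, the same sample can be used in every round.

\begin{lemma}\label{lem:balanced}
The set $\Omega$ is balanced with probability at least $1-6e^{-N}$.
\end{lemma}

\begin{proof}
Let $\Omega'$ be an independent copy of $\Omega$. For fixed $E$, Chebyshev's inequality shows that $|E\cap\Omega'|$ is within $\xi pN^2/2$ of its mean with probability at least $1/2$. So the probability that $\Omega$ is not balanced is at most twice the probability that some $E$ satisfies
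\[
\big|\,|E\cap\Omega|-|E\cap\Omega'|\,\big|>\xi pN^2/2.
\]
The symmetric difference $\Gamma$ of the two samples has at most $4pN^2$ elements, except with probability $e^{-2pN^2/3}$. Given such a $\Gamma$, independent fair coins decide which sample contains each of its elements. By Hoeffding's inequality, the displayed event has probability at most $2e^{-\xi^2pN^2/32}$ for each set $E\cap\Gamma$.

Write $Z_{i,j}=\langle z_i,z'_j\rangle$ with $z_i,z'_j\in\mathbb R^{2m^2}$, and apply Warren's bound to the polynomials $Z_{i,j}^2-1$ for $(i,j)\in\Gamma$. The number of sets $E\cap\Gamma$ is at most
\[
(32e\,pN/m^2)^{4m^2N}\le e^{\xi^2pN^2/64},
\]
because $pN\ge m^{153}$. The total probability is at most $6e^{-\xi^2pN^2/64}\le6e^{-N}$.
\end{proof}

From now on, fix a balanced $\Omega$. The only remaining randomness is in the seeds.

\medskip
\noindent\textbf{Light rows and the potential.}
Put $x_i=A_{i,.}/(\delta a_i)$. A list $I$ of rows \emph{represents} row $i$ if
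\begin{equation}\label{eq:rep}
x_i=\sum_{l\in I}c_lx_l+e\qquad\text{with }\|c\|_1\le2r\text{ and }\|e\|_2\le2 .
\end{equation}
The entry $B_{i,j}$ is the $j$th coordinate of $x_i$ multiplied by $\delta/(\lambda b_j)\le1$. So \eqref{eq:rep} implies
\begin{equation}\label{eq:repB}
\Big|B_{i,j}-\sum_{l\in I}c_lB_{l,j}\Big|\le2\qquad\text{for all }j.
\end{equation}

Let $\pi_t(i)$ be the probability that $t$ independent uniform rows fail to represent $i$. Splitting a list into $k$ parts gives $\pi_{tk}(i)\le\pi_t(i)^k$. Row $i$ is \emph{$t$-light} if $\pi_t(i)\le1/2$, and \emph{$t$-heavy} otherwise.

Let $V(I)$ be the largest volume of a parallelepiped spanned by a sublist of $(x_l)_{l\in I}$, where the empty list has volume $1$. Define all these notions for columns in the same way, using $x'_j=A_{.,j}/(\delta b_j)$, and write $V'$ for the column volume. The potential is
\[
\Phi=\EE\log_2V(I)+\EE\log_2V'(J),
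\]
where $I$ and $J$ are uniform lists of length $m+1$. It does not depend on $X$ or $\lambda$. All the vectors have norm at most $\sqrt N\,2^\Lambda\le2^{2\Lambda}$, so $0\le\Phi\le4r\Lambda$.

\begin{lemma}\label{lem:light}
The following statements and their transposes hold.
\begin{enumerate}
\item[(a)] The average of $\pi_t(i)$ over $i$ is at most $r/(t+1)$.
\item[(b)] Doubling the weights of a set of rows, of which $K$ are $m$-heavy, decreases $\Phi$ by at least $mK/(2rN)$.
\item[(c)] Let $f=Bw$ with $\|w\|_1\le\kappa$. If $|f_l|>\kappa$ for fewer than $N/(2t)$ rows $l$, then $|f_i|\le4r\kappa$ for every $t$-light row $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $I$ represents $i$ whenever $V(I,i)\le2V(I)$. Take a sublist of $I$ of maximal volume. It is linearly independent, so it has at most $r$ elements. Write $x_i=\sum c_lx_l+e$ over this sublist, with $e$ orthogonal to its span. Appending $x_i$ multiplies the volume by $\|e\|_2$. Replacing $x_l$ by $x_i$ multiplies it by at least $|c_l|$. Hence $\|e\|_2\le2$ and $|c_l|\le2$, which gives \eqref{eq:rep}.

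Call a position of a list \emph{pivotal} if deleting it divides $V$ by more than $2$. A pivotal position belongs to every sublist of maximal volume, so there are at most $r$ of them. By the previous paragraph, a position that is not represented by the others is pivotal. Exchangeability of $t+1$ uniform rows now gives (a).

For (b), doubling weights never increases $V(I)$. It at least halves $V(I)$ if a doubled row occupies a pivotal position. Indeed, the sublists that use this position lose a factor of at least $2$, and the others had volume below $V(I)/2$. The expected number of such positions is at least $(m+1)K/(2N)$, and there are never more than $r$. So one exists with probability at least $mK/(2rN)$.

For (c), write $f_l=\langle y,x_l\rangle$ with $y_j=w_j\delta/(\lambda b_j)$, so that $\|y\|_2\le\kappa$. A uniform list of $t$ rows avoids the exceptional rows with probability above $1/2$. It represents $i$ with probability at least $1/2$. Some list does both, and \eqref{eq:rep} gives $|f_i|\le2r\kappa+2\kappa\le4r\kappa$.
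\end{proof}

\medskip
\noindent\textbf{Analysis of the assignment.}
In a row assignment from $Y$ with parameters $(k,\kappa)$, call column $j$ \emph{clean} if $|Y_{l,j}-B_{l,j}|\le\kappa$ for every seed $l$. Call it \emph{dirty} otherwise.

\begin{lemma}\label{lem:assign}
Let $\kappa\ge1$, and suppose that at most $\beta N$ columns are dirty, where $(k+2)\beta\le1/(4t)$. With at most $4t(k+3)\xi N$ exceptions, every row represented by the seeds is output with error at most $26r^2\kappa$ in every clean $t$-light column. The transposed statement holds for a column assignment.
\end{lemma}

\begin{proof}
Let $D$ be the set of dirty columns, and let row $i$ be represented. By \eqref{eq:repB}, its representing coefficients satisfy \eqref{eq:lp} in every clean column. So each discarded subset contains a dirty column. By Helly's theorem, at most $(k+1)|\Omega_i\cap D|$ constraints are discarded.

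Let $c$ be the fitted coefficients and put $F_{i,.}=B_{i,.}-\sum_lc_lB_{l,.}$. In a clean observed column whose constraint was kept, $|F_{i,j}|\le4r\kappa+2r\kappa$. Thus $|F_{i,j}|>6r\kappa$ for at most $(k+2)|\Omega_i\cap D|$ observed columns.

Let $R$ be the set of represented rows for which $|F_{i,j}|>6r\kappa$ in at least $N/(2t)$ of all the columns. The vectors $F_{i,.}$ lie in the row space of $B$. So \eqref{eq:bal} applies to the set $\{(i,j):i\in R,\ |F_{i,j}|>6r\kappa\}$, as well as to $R\times D$. It gives
\[
\frac{|R|N}{2t}-\xi N^2\le(k+2)\big(\beta|R|N+\xi N^2\big).
\]
Hence $|R|\le4t(k+3)\xi N$.

Now let $i\notin R$ be represented. The vector $F_{i,.}$ is a combination of rows of $B$ with coefficients of $\ell_1$ norm at most $2r+1\le6r\kappa$. The transpose of Lemma \ref{lem:light}(c) gives $|F_{i,j}|\le24r^2\kappa$ in every $t$-light column. If the column is also clean, the output error is at most $24r^2\kappa+2r\kappa\le26r^2\kappa$.
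\end{proof}

Call a round \emph{good} if, after removing at most $\eps N/10$ rows and columns in total, $|Y''_{i,j}-B_{i,j}|\le m^2$ whenever both $i$ and $j$ are $m$-light.

\begin{lemma}\label{lem:good}
If \eqref{eq:inv} holds at the start of a round, then the round is good with conditional probability at least $3/4$.
\end{lemma}

\begin{proof}
Consider the row assignment, which has $m^5$ seeds. By Markov's inequality, \eqref{eq:inv} and Lemma \ref{lem:light}(a), each of the following events has probability at least $19/20$:
\begin{itemize}
\item at most $20m^{-11}N$ columns are dirty;
\item at most $20rm^{-5}N$ rows are not represented;
\item at most $20\cdot2^{-m^4}N$ of the $m$-light rows are not represented.
\end{itemize}
On these events, Lemma \ref{lem:assign} applies with $t=m^4$. Let $R$ be its exceptional set, so that $|R|\le m^{-40}N$.

By Lemma \ref{lem:light}(a), at most $2rm^{-4}N$ columns are $m^4$-heavy. Therefore, with probability at least $19/20$, all $m^2$ seeds of the column assignment are $m^4$-light and were clean in the row assignment. Also with probability at least $19/20$, these seeds represent all but $20\cdot2^{-m}N$ of the $m$-light columns.

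Suppose that all five events occur. Every represented row outside $R$ is then clean for the column assignment, so at most $m^{-4}N$ rows are dirty. Lemma \ref{lem:assign} applies again, now with $t=m$. It gives error at most $(26r^2)^2\le m^2$. The $m$-light rows and columns not covered by this bound number at most $(40\cdot2^{-m}+2m^{-40})N\le\eps N/10$.
\end{proof}

\medskip
\noindent\textbf{Analysis of the refinement.}

\begin{lemma}\label{lem:refine}
Every execution of operation (c) ends with \eqref{eq:inv} satisfied, whether or not the round is good.
\end{lemma}

\begin{proof}
The matrix $Z$ has rank at most $m^2+r\le k$, where $k=2m^2$. Its observed entries are at most $m^2$ in absolute value, because the set chosen in (b) is maximal. By \eqref{eq:bal}, at most $\xi N^2$ of its entries exceed $m^2$ in absolute value.

We first find a large bounded submatrix of $Z$. In any list of rows of $Z$, choose a basis of their span that has maximal volume. By Cramer's rule, every other row of the list is a combination of this basis with coefficients in $[-1,1]$. Put $\ell=\lfloor m^{25}/2\rfloor$ and draw $\ell$ uniform rows and $\ell$ uniform columns. Call a row \emph{covered} if it is a combination of the drawn rows with coefficients of $\ell_1$ norm at most $k$, and likewise for columns.

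By exchangeability, the expected fraction of uncovered rows is at most $k/(\ell+1)\le4m^{-23}$. With probability at least $3/4$, this fraction is at most $16m^{-23}$. The same holds for columns. With probability at least $1-\ell^2\xi\ge3/4$, the drawn rows and columns meet only in entries bounded by $m^2$. Fix an outcome with all three properties.

Let $Z^*$ be $Z$ with the uncovered rows and columns replaced by zeros. Its entries are at most $k^2m^2$ in absolute value. Factoring through a basis of its rows of maximal volume gives $\gamma_2(Z^*)\le k^3m^2\le m^9$. Moreover, $Z^*$ differs from $Z$ only on two rectangles, each with at most $16m^{-23}N^2$ positions. By \eqref{eq:bal},
\[
\sum_\Omega(Z_{i,j}-Z^*_{i,j})^2\le m^4(32m^{-23}+2\xi)pN^2\le34m^{-19}pN^2 .
\]
The objective value of $W$ is therefore at most $35m^{-19}pN^2$. Put $H_{i,j}=(W_{i,j}-Z^*_{i,j})^2$. The two bounds give $\sum_\Omega H_{i,j}\le138m^{-19}pN^2$.

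Taking tensor squares of the factor vectors shows that $\gamma_2(H)\le\gamma_2(W-Z^*)^2\le9m^{18}$. Any two sign vectors divide the positions into four rectangles. Apply Grothendieck's inequality with $D_{i,j}=\mathbf 1\{(i,j)\in\Omega\}-p$, and use \eqref{eq:bal} on these rectangles. This yields
\[
\sum_{i,j}H_{i,j}\le138m^{-19}N^2+72m^{18}\xi N^2\le139m^{-19}N^2 .
\]
Hence $|W-Z^*|>1/4$ in at most $\eps N^2/4$ positions. Also $Z^*\ne Z$ in at most $\eps N^2/4$ positions, and $Z\ne B-Y''$ in at most $\eps N^2/2$ positions. Everywhere else $|Y''+W-B|\le1/4$.

Rounding raises this error to at most $1/2$, and truncation does not increase it. Halving $\lambda$ then gives \eqref{eq:inv}.
\end{proof}

\medskip
\noindent\textbf{Conclusion.}
The invariant holds throughout, and $\Phi$ never increases. Consider a good round that reweights. Its chosen positions lie in distinct rows and distinct columns, and there are at least $\eps N/5$ of them. So at least $\eps N/10$ of them have an $m$-heavy row or column. By Lemma \ref{lem:light}(b), $\Phi$ decreases by at least $m\eps/(20r)$. Since $\Phi\le4r\Lambda$, there are at most $80r^2m^{15}\Lambda$ such rounds.

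At most $\Lambda$ rounds refine. Thus, if $\lambda>\delta$ after $T$ rounds, fewer than $T/2$ of them were good. By Lemma \ref{lem:good} and the Azuma--Hoeffding inequality, this has probability at most $e^{-T/8}\le e^{-N}$.

Suppose that $\lambda=\delta$ is reached. The weights satisfy
\[
\sum_i\log_2a_i\le T\eps N/4=50r^2\Lambda N/m.
\]
So $a_i>2^{\Lambda/4}$ for at most $200r^2N/m$ rows, and the same holds for columns. By \eqref{eq:inv}, outside a fraction $\eps+400r^2/m\le\eta$ of the positions,
\[
|X_{i,j}-A_{i,j}|\le2^{L-\Lambda/2}\le2^{-2L-2}.
\]
Distinct fractions with denominators at most $2^L$ differ by at least $2^{-2L}$. The final rounding therefore returns $A_{i,j}$ in all these positions. Together with Lemma \ref{lem:balanced}, this proves the theorem. \qed

\medskip
Since $N\ge(2/\eta)^{C_0}$, we have $7e^{-N}\le\eta$. Hence the \emph{expected} fraction of wrong entries is at most $2\eta$. We use the theorem in this form below.

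\section{Proof of Theorem \ref{th:allranks}}

\begin{lemma}\label{lem:span}
Suppose that every nonzero vector of the row space has at least $g'$ nonzero coordinates in $J$. A Bernoulli sample of $J$ of rate $q$ fails to span with probability at most $re^{-qg'/r}$. A uniform list of $k$ columns of $J$ fails to span with probability at most $r(1-g'/|J|)^{\lfloor k/r\rfloor}$. The transposed statements also hold.
\end{lemma}

\begin{proof}
The sample can be coupled to contain $r$ independent samples of rate $q/r$. The list contains $r$ independent lists of length $\lfloor k/r\rfloor$. Expose these parts in turn. If the columns seen so far do not span, some nonzero vector of the row space vanishes on them. The next part raises their rank unless it misses the support of that vector. A union bound over the $r$ parts gives both claims.
\end{proof}

Call $j_0\in J$ \emph{typical} if, with probability at least $7/8$, the column $M_{.,j_0}$ lies in the span of $s$ independent uniform columns of $J$. Among any $s+1$ columns, at most $r$ lie outside the span of the others. By exchangeability and Markov's inequality, at most a fraction $8r/s$ of $J$ is not typical.

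\begin{lemma}\label{lem:search}
Suppose that $N_0\le g$. Except with probability $O(r^2/s+r^2n^{-4})$, the column search ends without failure, every chosen $j_0$ is typical, and every vector added to $\UU$ equals the corresponding column $M_{.,j_0}$.
\end{lemma}

\begin{proof}
Each operation uses a batch that is independent of the earlier choices. Since $qG\ge2hs^2$, a row has too few entries for its draws with probability at most $e^{-qG/8}\le n^{-5}$. An event of probability at least $3/4$ fails to occur on a majority of $h$ independent lists with probability at most $e^{-h/8}\le n^{-5}$. We exclude these failures for all rows and operations, at a cost of $O(r^2n^{-4})$.

In (ii), each $y_l$ estimates a flagged row $i_l$ on $J$, with expected error fraction at most $2\eta$. Except with probability $2\eta s^3\le1/s$, its error fraction is at most $s^{-3}$. Assume that this holds for each of the at most $r^2$ vectors produced.

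A row in the span of the true rows $i_1,i_2,\ldots$ then fails to be matched on a list with probability at most $s^2\cdot rs^{-3}\le1/4$. Such a row is not flagged. So the rows $i_l$ are linearly independent, and (ii) produces at most $r$ vectors.

Now let $i$ be a row that is not flagged in the last test. It is matched on a random list with probability above $1/4$. Fix a matching combination for each list that has one. Suppose that this combination errs at one further uniform column $j$. Then the vector $(y_1(j),y_2(j),\ldots,M_{i,j})$ lies outside the span of the corresponding vectors of the list. By exchangeability, this has probability at most $(r+1)/(s^2+1)$. Hence some combination of the $y_l$ disagrees with row $i$ on at most a fraction $8r/s^2$ of $J$.

Fewer than $g$ rows are flagged in the last test, so the unflagged rows span. Choose a basis among them. Let $D\subset J$ consist of the disagreement positions of these basis rows and the erroneous positions of the $y_l$. Then $|D|\le9r^2G/s^2$. On $J\setminus D$, the $y_l$ are correct and \emph{every} row of $M$ is a combination of them.

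Except with probability $8r/s+9r^2/s^2$, the column $j_0$ is typical and lies outside $D$. In that case, a list drawn in (iii) avoids $D$ and has $M_{.,j_0}$ in its span with probability at least $7/8-9r^2/s\ge3/4$. On such a list, row $i$ has a matching combination $\sum_lc_ly_l$. For any such combination, $M_{i,.}-\sum_lc_lM_{i_l,.}$ vanishes on the list, and hence at $j_0$. So every row predicts $M_{i,j_0}$ correctly.

Finally, a flagged column lies outside $\UU$. The dimension of $\UU$ therefore increases each time, and the outer loop adds at most $r$ vectors.
\end{proof}

\noindent\textbf{Conclusion.}
Under the hypothesis of the theorem, with $C$ large, we have $N_0\le G\le g$. Since $p\le1$ and $g\le n$, the hypothesis also forces $n$ to be at least a large power of $2r/\alpha$. With $C_2$ large, the failure probability in Lemma \ref{lem:search} is at most $\alpha/2$.

By Lemma \ref{lem:span}, except with probability $(r+1)n\,re^{-qg/r}\le\alpha/2$, the rows revealed for each column span in every execution of (i). Then exactly the columns outside $\UU$ are flagged.

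Suppose that $\UU$ is smaller than the column space. A linear functional that vanishes on $\UU$, but not on the column space, gives a nonzero vector of the row space that is supported on the flagged columns. So at least $g\ge G$ columns are flagged, and the search continues. It therefore ends with $\UU$ equal to the column space. Each column is then the only vector of $\UU$ that agrees with its observed entries, and the algorithm outputs $M$. \qed

\section{Proof of Theorem \ref{th:main}}

Throughout, $n$ is large and all estimates are uniform in $M$ and $p$. Choose $c\le1/100$ so small that $(2r/\eta)^{C_0}+1\le\sqrt{\ln n}$. Note that $r\le s^{1/10}$.

If $(1-p)^g>n^{-0.9}$, then $\PP(\mathcal S)\le\exp(-n^{0.1})$ by \eqref{eq:necessary}. We may therefore assume that $(1-p)^g\le n^{-0.9}$. As $p\le1/2$, this gives
\begin{equation}\label{eq:sizes}
g\ge\ln n,\qquad qg\ge\frac{\ln n}{32r^2},\qquad N_0\le g,\qquad \frac{\ln n}{32r^2}\le qN\le200rs^2\ln n .
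\end{equation}
In particular, the conclusions of Lemma \ref{lem:search} hold for both searches with probability $1-o(1)$. Then $\UU$ lies in the column space. If the algorithm stops in Step 1 and $\mathcal S$ holds, its output is therefore $M$. It remains to analyze Steps 2 and 3, for which we need two lemmas. Each also holds in transposed form.

\begin{lemma}\label{lem:thin}
Delete each column independently with probability at most $e^{-\sqrt s}$. With probability at least $1-1/n$, every nonzero vector of the row space keeps at least $g/2$ nonzero coordinates.
\end{lemma}

\begin{proof}
It suffices to consider supports that are minimal under inclusion. Each is determined by $\rho-1$ independent columns on which the vector vanishes, so there are at most $n^r$ of them. A support of size $k\ge g$ loses half of its elements with probability at most $(4e^{-\sqrt s})^{k/2}$. The claim follows from $g\ge\ln n$ and $r\le s^{1/10}$.
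\end{proof}

\begin{lemma}\label{lem:rich}
Let $t$ and $H$ be positive integers with $tr\le\min\{g,H\}$. The set $\Omega_i$ fails to contain $t$ disjoint bases with probability at most $2^H(1-p)^{(g-tr)(1-tr/H)}$.
\end{lemma}

\begin{proof}
Write $\Omega_i$ as the union of $H$ independent Bernoulli samples of rate $1-(1-p)^{1/H}$. Build the bases one after another. From each sample, try to take one unused column that extends the current partial basis. At least $g-tr$ columns qualify, so each attempt fails with conditional probability at most $(1-p)^{(g-tr)/H}$. If the construction is not completed, at least $H-tr$ attempts fail. Take a union bound over the set of failed attempts.
\end{proof}

\medskip
\noindent\textbf{The selected submatrix.}
We claim that, with probability $1-o(1)$, every nonzero vector $f$ of the row space has at least $s^{-3}N$ nonzero coordinates in $J^*$.

Suppose first that $f_{j_0}\ne0$ for some column $j_0$ chosen in the search. Since $j_0$ is typical, $s$ uniform columns of its set $J$ meet the support of $f$ with probability at least $7/8$. So $J$ contains at least $7G/(8s)\ge s^{-3}N$ elements of this support.

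Otherwise, every column in the support of $f$ lies outside $\UU$. Such a column is flagged in the last execution of (i) if its revealed rows span. By Lemma \ref{lem:span} and \eqref{eq:sizes}, the revealed rows fail to span with probability at most $e^{-\sqrt s}$, independently over the columns. Apply Lemma \ref{lem:thin} to each of the at most $r+1$ executions of (i). It shows that $J^*$ contains at least $g/2$ elements of the support. By \eqref{eq:sizes}, $g/2\ge N/(12800r^3s^2)\ge s^{-3}N$.

This proves the claim, and the same argument applies to $I^*$. By Lemma \ref{lem:span}, a uniform list of $s^4$ columns of $J^*$, or of $s^4$ rows of $I^*$, fails to span with probability at most
\begin{equation}\label{eq:listspan}
re^{1-s/r}\le\exp(-s^{0.8}).
\end{equation}

\medskip
\noindent\textbf{Step 2.}
The expected error fraction of $X$ is at most $2s^{-20}$. By Markov's inequality and \eqref{eq:listspan}, the following hold with probability $1-o(1)$:
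\begin{itemize}
\item the chosen rows span, and the chosen columns span;
\item all $s^8$ entries in their intersection are correct;
\item at most a fraction $s^{-10}$ of $J^*$ has an error in any of the chosen rows.
\end{itemize}
The intersection then has rank $\rho$, so \eqref{eq:link} holds. Moreover, $\widehat v_j=v_j$ outside a fraction $s^{-10}$ of $J^*$.

\medskip
\noindent\textbf{The first two passes.}
By \eqref{eq:sizes}, $qN\ge2\tau s^4$. So a row or column has too few entries for its draws with probability at most $e^{-qN/8}$. Put $\varphi=\exp(-\sqrt{\ln n})$.

In (P1), a list spans and contains only correct $\widehat v_j$ with probability at least $3/4$. On such a list, $u_i$ is the only solution. Thus
\[
\PP(\widehat u_i\ne u_i)\le e^{-\tau/8}+e^{-qN/8}\le\varphi^2.
\]
With probability at least $1-\varphi$, at most a fraction $\varphi$ of the $\widehat u_i$ are wrong. Condition on such an outcome.

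In (P2), a column can be assigned a wrong vector only if every one of its lists contains a wrong $\widehat u_i$. This has probability at most $(s^4\varphi)^\tau\le n^{-2}$. A column is left unassigned with probability at most
\[
\tau\big(s^4\varphi+\exp(-s^{0.8})\big)+e^{-qN/8}\le e^{-\sqrt s},
\]
independently over the columns. Let $J_1$ be the set of assigned columns. With probability $1-o(1)$, all their vectors are correct. By Lemma \ref{lem:thin}, we may also assume that every nonzero vector of the row space has at least $g/2$ nonzero coordinates in $J_1$. By induction, every assignment made in (P3) is then correct.

\medskip
\noindent\textbf{The last pass.}
Call a row or column \emph{rich} if its observed positions contain $\tau$ disjoint bases, and \emph{poor} otherwise. Apply Lemma \ref{lem:rich} with $t=\tau$ and $H=100\tau r=o(\ln n)$. Since $1-p\ge1/2$, a given row or column is poor with probability at most
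\[
2^{H+\tau r}n^{-0.9\cdot0.99}\le n^{-0.8}.
\]

We first show that all rich columns are assigned. At most $12r^2+3$ batches have been used, so one is unused. Fix a column $j$. Condition on everything that determines $J_1$, and on the observed positions of column $j$. If $j$ is rich, fix $\tau$ disjoint bases of rows among these positions.

Outside column $j$, the unused batch is independent of the conditioning. A row is assigned if this batch reveals a spanning subset of $J_1\setminus\{j\}$ in it. By Lemma \ref{lem:span}, this fails with probability at most $re^{-q(g/2-1)/r}\le\varphi$, independently over the rows. Column $j$ is assigned unless each of its $\tau$ bases contains a failed row. That event has probability at most $(r\varphi)^\tau\le n^{-2}$.

Next fix a row $i$ and condition on $\Omega_i$. The columns in $\Omega_i$ are poor independently, each with probability at most $n^{-0.8}$, because an extra observed entry can only help.
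\begin{itemize}
\item If $i$ is rich, fix $\tau$ disjoint bases in $\Omega_i$. All of them contain a poor column with probability at most $(rn^{-0.8})^\tau\le n^{-2}$.
\item If $i$ is poor but $\Omega_i$ spans, fix one basis in $\Omega_i$. It contains a poor column with probability at most $rn^{-0.8}$.
\end{itemize}
Row $i$ is itself poor with probability at most $n^{-0.8}$. So the probability that some $\Omega_i$ spans but contains no basis of rich columns is at most
\[
n\,(n^{-2}+rn^{-1.6})=o(1).
\]

\medskip
\noindent\textbf{Conclusion.}
Outside an event of probability $o(1)$, every row whose observed columns span is assigned correctly. On $\mathcal S$, these are all the rows. Every column is then assigned correctly too, because its observed rows span. The output is $M$. \qed

\section{Proof of Corollary \ref{cor:threshold}}

The second claim follows from \eqref{eq:necessary}. For the first, the hypothesis and $p\le1/2$ give $g\ge\ln n\ge r$. Apply Lemma \ref{lem:rich} with $t=1$ and $H=\lceil4r/\gamma\rceil$. The observed positions of a given row or column fail to span with probability at most
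\[
2^{H+r}n^{-(1+\gamma)(1-\gamma/4)}\le n^{-1-\gamma/2+o(1)}.
\]
A union bound over the $2n$ rows and columns gives $\PP(\mathcal S)\to1$, and Theorem \ref{th:main} completes the proof. \qed

\end{document}
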